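\documentclass[letterpaper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}

\title{The exact zero-free region of the independence polynomial\\ at the scale of its smallest root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Z_G$ be the independence polynomial of a graph $G$, and let $\rho(G)$ be the smallest modulus of its roots. By the work of Shearer and of Scott and Sokal, $\rho(G)$ is the threshold of the Lov\'asz local lemma on $G$. We determine exactly how far, in each direction of the complex plane, $Z_G$ must remain zero-free beyond the disk of radius $\rho(G)$. We give an explicit domain $\Omega_\infty$, meeting the real line in $(-1,e^2)$, such that no graph has a root in $\rho(G)\Omega_\infty$, while the normalized roots $\lambda/\rho(G)$ are dense in the complement of $\Omega_\infty$.

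For every $d\ge2$ we also find the corresponding exact domain $\Omega_d$ for vertex-weighted graphs of maximum degree $d+1$, and for matching polynomials of hypergraphs with edges of size at most $d+1$. The latter is a sharp hypergraph counterpart of the Heilmann--Lieb theorem. The boundary of $\Omega_d$ is also a computational threshold. For weights $\bx$ in Shearer's region, $Z_G(\zeta\bx)$ can be approximated in deterministic polynomial time on bounded degree graphs when $\zeta\in\Omega_d$, and approximation is hard at every Gaussian rational $\zeta$ outside its closure. The proofs rest on a normalized recurrence for which convex trapping regions are a complete, and not only a sound, certificate of zero-freeness.
\end{abstract}

\section{Introduction}

For a finite graph $G=(V,E)$ and $\bz\in\CC^V$, write
\[
Z_G(\bz):=\sum_{I\subseteq V\text{ independent}}\ \prod_{v\in I}z_v .
\]
Setting every $z_v$ equal to $\lambda$ gives the independence polynomial $Z_G(\lambda)$, which is the partition function of the hard-core lattice gas. Its complex roots govern phase transitions, the Lov\'asz local lemma, and the complexity of approximate counting.

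The roots nearest the origin are well understood. Let $\rho(G)$ be the smallest modulus of a root of $Z_G(\lambda)$, and define \emph{Shearer's region}
\[
\cS(G):=\{\bx\in[0,\infty)^V: Z_{G[A]}(-\bx)>0\text{ for all }A\subseteq V\}.
\]
It consists of the probability vectors for which the local lemma holds with dependency graph $G$. Let $\cG_{d+1}$ be the class of graphs of maximum degree at most $d+1$.

\begin{theorem}[\textbf{\cite{Shearer}; Theorem 2.10 and Corollary 5.7 of \cite{SS}}]\label{thm:shearer}
For $\bx\in[0,\infty)^V$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\bx\in\cS(G)$.
\item[(b)] Some path in $[0,\infty)^V$ joins $0$ to $\bx$, and $Z_G(-\mathbf y)>0$ at each point $\mathbf y$ of it.
\item[(c)] $Z_G(\bz)\ne0$ whenever $|z_v|\le x_v$ for all $v$.
\end{enumerate}
In particular, $-\rho(G)$ is a root, and the constant vector $x$ lies in $\cS(G)$ if and only if $x<\rho(G)$. For $G\in\cG_{d+1}$ with $d\ge 2$ one has $\rho(G)>\lambda^*(d):=d^d/(d+1)^{d+1}$.
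\end{theorem}

\paragraph{Zero-free regions and algorithms}
The interpolation method of Barvinok~\cite{Barvinok}, as implemented by Patel and Regts~\cite{PatelRegts}, turns a zero-free neighborhood of the segment $[0,\lambda]$ into a fully polynomial time approximation scheme (FPTAS) on bounded degree graphs. Harvey, Srivastava and Vondr\'ak~\cite{HSV} gave such a scheme in all the polydisks of Theorem~\ref{thm:shearer}, given a constant slack. But disks do not tell the whole story. On $\cG_{d+1}$, the problem stays tractable along the positive axis up to $\lambda_c(d):=d^d/(d-1)^{d+1}$~\cite{Weitz}, and becomes hard after that~\cite{SlySun}. One would like to know the threshold in every direction.

\paragraph{Known results}
Peters and Regts~\cite{PetersRegts} proved Sokal's conjecture that a neighborhood of $[0,\lambda_c(d))$ is zero-free for $\cG_{d+1}$. They also singled out a cardioid-shaped region, outside which approximation is hard~\cite{BGGS}. Buys~\cite{Buys} found roots inside the cardioid. Bencs and Csikv\'ari~\cite{BC}, and then Bencs, Csikv\'ari, Srivastava and Vondr\'ak~\cite{BCSV}, obtained several explicit zero-free regions. The method of~\cite{BCSV} is to exhibit a convex set that traps the tree recurrence. Its authors point out that such a certificate is sound but may not be complete, and that an exact description of the zero-free region is open. The only exact non-real piece of boundary that we know of is an arc in the limit $d\to\infty$, due to Bencs, Buys and Peters~\cite{BBP}.

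All of these regions are measured against the worst graph of a given degree. Theorem~\ref{thm:shearer} is finer: it is sharp for each graph and each weight vector. We ask for a result of this finer kind in the whole plane. \emph{If $\bx\in\cS(G)$, for which complex $\zeta$ must $Z_G(\zeta\bx)$ be non-zero?}

\subsection{Contributions}

We answer this question completely, for every degree bound and for unrestricted graphs.

Let $\cL_{d+1}$ be the class of graphs with a family of cliques that covers every edge and contains each vertex at least once and at most $d+1$ times. This class contains $\cG_{d+1}$. Its members are the line graphs of hypergraphs with (possibly repeated) edges of size at most $d+1$, so their independence polynomials are the matching generating polynomials of these hypergraphs. For $d=\infty$, both $\cL_{d+1}$ and $\cG_{d+1}$ mean the class of all graphs.

\begin{definition}[\textbf{The domain $\Omega_d$}]\label{def:omega}
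Let $d\ge2$ be an integer, let $k:=d+1$, and let $0<\theta<\pi$. Let $c\in(\theta,\pi)$ be the solution of
\begin{equation}\label{eq:c}
d^2\sin^2\frac ck-\sin^2\frac{dc}k=(d^2-1)\sin^2\frac\theta k .
\end{equation}
Split $c=a+b$ so that $\gamma_+:=(db-a+\theta)/k$ and $\gamma_-:=(da-b-\theta)/k$ are positive and the two quantities
\begin{equation}\label{eq:F}
F_+:=\frac{\sin a\,\sin^d b}{\sin^{k}\gamma_+},\qquad F_-:=\frac{\sin b\,\sin^d a}{\sin^{k}\gamma_-}
\end{equation}
are equal. Their common value is $R_d(\theta)$. For $d=\infty$, take $a,b>0$ and replace \eqref{eq:c} and \eqref{eq:F} by
\begin{equation}\label{eq:inf}
c^2-\sin^2c=\theta^2,\qquad F_+:=\frac{\sin a}{\sin b}\,e^{(c-\theta)\cot b},\qquad F_-:=\frac{\sin b}{\sin a}\,e^{(c+\theta)\cot a}.
\end{equation}
Finally put $R_d(\pi):=1$, $R_d(0):=\big(\frac{d+1}{d-1}\big)^{d+1}$ and $R_\infty(0):=e^2$, and let
\[
\Omega_d:=\{re^{\iota\theta}: |\theta|\le\pi,\ 0\le r<R_d(|\theta|)\}.
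\]
\end{definition}

We check in Section~\ref{sec:curve} that $c$, $a$ and $b$ exist and are unique, and that $R_d$ is continuous. Thus $\Omega_d$ is a star-shaped Jordan domain. Some rounded values, which play no role in the proofs, indicate its shape.
\begin{center}
\begin{tabular}{c|ccccc}
$\theta$ & $0$ & $\pi/4$ & $\pi/2$ & $3\pi/4$ & $\pi$\\ \hline
$R_2(\theta)$ & $27$ & $16.0$ & $8.0$ & $3.3$ & $1$\\
$R_\infty(\theta)$ & $7.4$ & $4.3$ & $2.3$ & $1.3$ & $1$
\end{tabular}
\end{center}

\begin{theorem}\label{thm:roots}
For every $2\le d\le\infty$, the closure of the set
\[
\{\lambda/\rho(G): G\in\cL_{d+1},\ Z_G(\lambda)=0\}
\]
is exactly $\CC\setminus\Omega_d$.
\end{theorem}

For $d=1$, the Heilmann--Lieb theorem~\cite{HL} confines the normalized roots to $(-\infty,-1]$. Theorem~\ref{thm:roots} gives the optimal replacement of this ray for hypergraphs of every rank, and for arbitrary graphs. In the weighted setting, the same domain is already optimal for bounded degree trees.

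\begin{theorem}\label{thm:weighted}
Let $2\le d\le\infty$.
\begin{enumerate}
\item[(a)] If $\zeta\in\overline{\Omega_d}$, then $Z_G(\zeta\bx)\ne0$ for every $G\in\cL_{d+1}$ and every $\bx\in\cS(G)$.
\item[(b)] If $\zeta\notin\overline{\Omega_d}\cup[0,\infty)$, then $Z_T(\zeta\bx)=0$ for some tree $T\in\cG_{d+1}$ and some $\bx\in\cS(T)$. If $\zeta\in\QQ[\iota]$, then $\bx$ can be taken rational.
\end{enumerate}
\end{theorem}

Both theorems come from a criterion, Theorem~\ref{thm:criterion}, which also allows $\zeta$ to vary from vertex to vertex. It characterizes \emph{all} sets of multipliers that preserve zero-freeness.

Since $\lambda^*(d)R_d(0)=\lambda_c(d)$, the Peters--Regts theorem follows by inserting the bound $\rho(G)>\lambda^*(d)$. In the same way, any lower bound on $\rho(G)$ for a particular family of graphs extends at once from a disk to the domain $\rho(G)\Omega_d$.

\paragraph{Algorithmic implications}
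The zero-free region is also the exact region of tractability. A \emph{multiplicative $\varepsilon$-approximation} of $Z$ is a number $Ze^{u}$ with $|u|\le\varepsilon$.

\begin{theorem}\label{thm:complexity}
Fix $2\le d\le\infty$ and $\zeta\in\QQ[\iota]$. For $\delta>0$, consider inputs consisting of an $n$-vertex graph $G\in\cL_{d+1}$ and a rational vector $\bx$ with $(1+\delta)\bx\in\cS(G)$.
\begin{enumerate}
\item[(a)] If $\zeta\in\overline{\Omega_d}$, then for every $\delta>0$ a multiplicative $\varepsilon$-approximation of $Z_G(\zeta\bx)$ can be computed deterministically in time $(n/\varepsilon)^{O(\log\Delta)}$ times a polynomial in the input length. Here $\Delta\ge2$ bounds the degrees of $G$. For $\zeta\in\Omega_d$ one may take $\delta=0$.
\item[(b)] If $\zeta\notin\overline{\Omega_d}\cup[0,\infty)$, then for some $\delta>0$ it is \#P-hard to approximate $|Z_G(\zeta\bx)|$ within a factor $1.001$.
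\item[(c)] If $\zeta>R_d(0)$ is real, then for some $\delta>0$ there is no randomized fully polynomial approximation scheme for $Z_G(\zeta\bx)$, unless NP${}={}$RP.
\end{enumerate}
Parts (b) and (c) hold already on bounded degree graphs in $\cG_{d+1}$.
\end{theorem}

\paragraph{What remains open}
We do not determine the unnormalized zero-free region of $Z_G(\lambda)$ over $\cG_{d+1}$. For that problem we obtain only the inner bound $\lambda^*(d)\overline{\Omega_d}$, which we compare with~\cite{BCSV} in Remark~\ref{rem:compare}. For finite $d$, our optimality proofs use either vertex weights or large cliques. We also do not know whether Theorem~\ref{thm:roots} extends from $\cL_{d+1}$ to graphs with no induced $K_{1,d+2}$, as the Heilmann--Lieb theorem extends to claw-free graphs~\cite{CS}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:rec} we derive the normalized recurrence, and in Section~\ref{sec:crit} we prove that invariant sectors characterize zero-freeness. Section~\ref{sec:curve} solves a maximization problem in two angles, and Section~\ref{sec:region} deduces Theorems~\ref{thm:roots} and~\ref{thm:weighted} from it. The last two sections are independent of each other. Section~\ref{sec:cons} gives consequences for bounded degree graphs and repulsive gases, and Section~\ref{sec:complexity} proves Theorem~\ref{thm:complexity}.

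\subsection{Related work}
Without normalization, the roots of independence polynomials are dense in $\CC$~\cite{BHN}. Goldwurm and Santini~\cite{GS} showed that $-\rho(G)$ is the only root of modulus $\rho(G)$, and Csikv\'ari~\cite{Csikvari} gave another proof. Prakash and Sharma~\cite{PS} quantified the gap between $\rho(G)$ and the moduli of the other roots of a connected graph. Our bounds are directional instead, and do not depend on the number of vertices. Wan, Wang and Fan~\cite{WWF} extended to hypergraphs the part of the Heilmann--Lieb theorem that concerns the extreme root. Zero-free neighborhoods of intervals of the positive axis are also known for graphs with forbidden induced subgraphs~\cite{JP} and for graphs of bounded connective constant~\cite{CSS}. The link between unnormalized zeros and hardness on $\cG_{d+1}$ is studied in~\cite{BGGS,dBBGPR}.

Several of our tools are borrowed. Induction on ratios of partition functions goes back to~\cite{HL,Shearer,SS}. Bounds on the arguments of these ratios were used in~\cite{PetersRegts,BC}. Convexity in the coordinate $\log(1+w)$, which we use in Lemma~\ref{lem:suff}, is the central device of~\cite{BCSV}; see Theorem 3.5 and Lemma 4.2 there. The role of two-step orbits is anticipated in~\cite{Buys,BBP}. The new step is to divide $Z_G(\zeta\bx)$ by $Z_G(-\bx)$. The recurrence then contains a free positive parameter, which forces the trapping region to be a sector and leaves only two angles to optimize.

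\section{Preliminaries}\label{sec:prelim}

\paragraph{Sectors}
We write $\iota$ for the imaginary unit and take $\arg$ in $(-\pi,\pi]$. A \emph{sector} is a set
\[
C(a,b):=\{re^{\iota\phi}: r\ge0,\ -b\le\phi\le a\},\qquad a,b\in[0,\pi),\quad a+b\le\pi .
\]
It is a closed convex cone that contains $1$ and does not contain $-1$. If $1+Y\in C(a,b)$, then
\begin{align}
\Im(e^{-\iota a}Y)&\le\sin a,\label{eq:U}\\
-\Im(e^{\iota b}Y)&\le\sin b.\label{eq:L}
\end{align}
Conversely, suppose $a,b>0$. Then $1+Y\in C(a,b)$ follows from \eqref{eq:U} alone when $\Im Y\ge0$, and from \eqref{eq:L} alone when $\Im Y\le0$.

For $0<a<\pi$, as $t$ runs over $[0,\infty)$, the angle $y=\arg(1+te^{\iota a})$ runs over $[0,a)$. The sine rule gives
\begin{equation}\label{eq:sine}
|1+te^{\iota a}|=\frac{\sin a}{\sin(a-y)} .
\end{equation}

\paragraph{Graphs and independence polynomials}
We abbreviate $Z_{G[A]}$ to $Z_A$, and write $N(v)$ for the set of neighbors of $v$. If $K$ is a clique and $B=A\setminus K$, then an independent set contains at most one vertex of $K$, so
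\begin{equation}\label{eq:clique}
Z_A(\bz)=Z_B(\bz)+\sum_{v\in A\cap K}z_v\,Z_{B\setminus N(v)}(\bz).
\end{equation}
The set $\cS(G)$ is relatively open in $[0,\infty)^V$, and by Theorem~\ref{thm:shearer}(c) it is closed under decreasing coordinates.

\begin{lemma}\label{lem:extend}
Let $K$ be a clique of $G$ and let $\bx\in[0,\infty)^V$. If the restriction of $\bx$ lies in $\cS(G-K)$ and $Z_G(-\bx)>0$, then $\bx\in\cS(G)$.
\end{lemma}
\begin{proof}
Starting from $0$, raise the weights outside $K$ linearly to their final values, and then do the same on $K$. During the first stage $Z_G$ is positive by assumption. During the second it is affine by \eqref{eq:clique}, and positive at both ends. Now apply Theorem~\ref{thm:shearer}(b).
\end{proof}

\section{A normalized recurrence for the independence polynomial}\label{sec:rec}

In this section and the next, $d\ge2$ is a fixed integer. Given $\bx\in\cS(G)$ and complex \emph{multipliers} $\zeta_v$, put $z_v:=\zeta_vx_v$ and
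\[
Q(A):=\frac{Z_A(\bz)}{Z_A(-\bx)}\qquad(A\subseteq V).
\]

\begin{lemma}\label{lem:rec}
Let $K$ be a clique, let $B=A\setminus K$, and suppose that $Q(B)\ne0$. Then
\begin{equation}\label{eq:rec}
\frac{Q(A)}{Q(B)}=1+\sum_{v\in A\cap K}t_v\left(1+\zeta_v\frac{Q(B\setminus N(v))}{Q(B)}\right),
\qquad t_v:=\frac{x_vZ_{B\setminus N(v)}(-\bx)}{Z_A(-\bx)}\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
At $-\bx$, identity \eqref{eq:clique} says that $Z_B(-\bx)/Z_A(-\bx)=1+\sum_v t_v$. At $\bz$, after division by $Z_A(-\bx)$, it therefore reads
\[
Q(A)=\Big(1+\sum_vt_v\Big)Q(B)+\sum_vt_v\,\zeta_v\,Q(B\setminus N(v)).
\]
Divide by $Q(B)$.
\end{proof}

The weights enter \eqref{eq:rec} only through the numbers $t_v$. On a tree, these can be prescribed at will, as we show next.

\begin{definition}[\textbf{Reachable values}]
Let $L\subseteq\CC$. A number is \emph{reachable} from $L$ if it arises from finitely many applications of the following rule. Suppose that $\zeta\in L$, that $0\le j\le d$, that $Y_1,\dots,Y_j$ are reachable, and that $t_1,\dots,t_j\ge0$ satisfy $w_i:=t_i(1+Y_i)\ne-1$. Then
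\begin{equation}\label{eq:rule}
Y=\frac{\zeta}{\prod_{i=1}^j(1+w_i)}
\end{equation}
is reachable. We write $D:=\{t(1+Y):t\ge0,\ Y\text{ reachable}\}$. Restricting all the numbers $t_i$ and $t$ to be rational defines \emph{rationally reachable} values and the set $D_\QQ$.
\end{definition}

\begin{lemma}\label{lem:realize}
Let $Y$ be reachable as in \eqref{eq:rule}, and let $s\in[0,1)$. There exist a rooted tree $(T,o)$, weights $\bx\in\cS(T)$ and multipliers in $L$ such that $Z_{T-o}(\bz)\neq0$ and
\begin{equation}\label{eq:realize}
\frac{Z_T(-\bx)}{Z_{T-o}(-\bx)}=1-s,\qquad \frac{Z_T(\bz)}{Z_{T-o}(\bz)}=1+sY .
\end{equation}
The root has $j$ children, and every vertex has at most $d$. If $Y$ is rationally reachable and $s$ is rational, then $\bx$ is rational.
\end{lemma}
\begin{proof}
By induction, take such a tree $T_i$ for $Y_i$ and $s_i:=t_i/(1+t_i)$. We have
\[
1+s_iY_i=(1-s_i)(1+w_i)\ne0,
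\]
so $Z_{T_i}(\bz)\ne0$. Join the roots of the $T_i$ to a new root $o$, with multiplier $\zeta$ and weight $x_o:=s\prod_i(1-s_i)$. By \eqref{eq:clique}, the two ratios in \eqref{eq:realize} equal
\[
1-\frac{x_o}{\prod_i(1-s_i)}=1-s\qquad\text{and}\qquad 1+\frac{\zeta x_o}{\prod_i(1+s_iY_i)}=1+sY .
\]
Lemma~\ref{lem:extend} with $K=\{o\}$ gives $\bx\in\cS(T)$.
\end{proof}

\section{A complete criterion for zero-freeness}\label{sec:crit}

\begin{definition}[\textbf{Admissible multipliers}]
A number $\zeta$ is \emph{admissible} for a sector $C$ if
\[
1+\frac{\zeta}{\prod_{i=1}^d(1+w_i)}\in C\qquad\text{for all }w_1,\dots,w_d\in C .
\]
\end{definition}

Since $0\in C$, the same inclusion then holds with fewer than $d$ factors.

\begin{theorem}\label{thm:criterion}
For any set $L\subseteq\CC$, the following are equivalent.
\begin{enumerate}
\item[(i)] $Z_G\big((\zeta_vx_v)_{v\in V}\big)\ne0$ for all $G\in\cL_{d+1}$, all $\bx\in\cS(G)$ and all $\zeta_v\in L$.
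\item[(ii)] The same holds for all trees in $\cG_{d+1}$.
\item[(iii)] There is a sector for which every element of $L$ is admissible.
\end{enumerate}
If $L\subseteq\QQ[\iota]$, it is enough to assume (ii) for rational $\bx$.
\end{theorem}

\begin{proof}
Clearly (i) implies (ii).

\emph{(iii) implies (i).} Let $C$ be the sector, and let $\mathcal K$ be a family of cliques showing that $G\in\cL_{d+1}$. We prove by induction on $|A|$ that
\begin{equation}\label{eq:ind}
Q(A)\ne0\qquad\text{and}\qquad \frac{Q(A)}{Q(A\setminus K)}\in1+C\quad\text{for every }K\in\mathcal K .
\end{equation}
This is clear for $A=\emptyset$. Otherwise, let $K\in\mathcal K$ meet $A$, and put $B=A\setminus K$.

For $v\in A\cap K$, the set $B\setminus N(v)$ is obtained from $B$ by deleting, one after another, the at most $d$ other cliques of $\mathcal K$ that contain $v$. By induction, $Q(B)/Q(B\setminus N(v))$ is thus a product of at most $d$ elements of $1+C$. Admissibility now gives
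\[
1+\zeta_v\,Q(B\setminus N(v))/Q(B)\in C .
\]
As $C$ is a convex cone, Lemma~\ref{lem:rec} yields $Q(A)/Q(B)\in1+C$. Since $-1\notin C$, it follows that $Q(A)\ne0$. For cliques that miss $A$, the ratio in \eqref{eq:ind} equals $1$. This completes the induction, and $A=V$ gives (i).

\emph{(ii) implies (iii).} If $L\subseteq\{-1,0\}$, the sector $[0,\infty)$ works. So fix $\zeta_0\in L\setminus\{-1,0\}$, and note that $1+\zeta_0\in D\setminus\{0\}$.

We first claim that
\begin{equation}\label{eq:glue}
w+w'\ne-1\qquad\text{for all }w,w'\in D .
\end{equation}
Write $w=t(1+Y)$ and $w'=t'(1+Y')$. Apply Lemma~\ref{lem:realize} to $Y$ with $s=t/(1+t+t')$, and to $Y'$ with $s'=t'/(1+t+t')$. Join the two roots by an edge $K$. The result is a tree in $\cG_{d+1}$. By \eqref{eq:clique}, its partition function at $-\bx$ is a positive multiple of $1-s-s'>0$, so Lemma~\ref{lem:extend} places $\bx$ in its Shearer region. Its partition function at $\bz$ is a multiple of
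\[
1+sY+s'Y'=(1-s-s')(1+w+w').
\]
Hence (ii) implies \eqref{eq:glue}. In particular $D$ contains no negative real number, so rule \eqref{eq:rule} applies to all $w_i\in D$.

Let $a$ and $-b$ be the supremum and the infimum of $\arg w$ over $w\in D\setminus\{0\}$. We check that $C(a,b)$ is a sector.
\begin{itemize}
\item For non-zero $w\in D$, the points $1+\zeta_0/(1+tw)$ lie in $D$ and tend to $1$ as $t\to\infty$. So $a,b\ge0$.
\item If $a+b>\pi$, then $-1$ is a positive combination of two elements of $D$, contrary to \eqref{eq:glue}. So $a+b\le\pi$.
\item Suppose $a=\pi$, so that $b=0$, and pick $w\in D$ with $\arg w>\pi/2$. As $t$ runs over $[0,\infty)$, the argument of $\zeta_0/(1+tw)^d$ sweeps out an interval of length $d\arg w>\pi$. So $1+\zeta_0/(1+tw)^d\in D$ has negative imaginary part for an open set of $t$, contradicting $b=0$. Thus $a<\pi$, and likewise $b<\pi$.
\end{itemize}

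Put $C=C(a,b)$. Then $D\subseteq C$, and both boundary rays of $C$ lie in $\overline D$. Fix $\zeta\in L$. The function $\Phi(w_1,\dots,w_d):=1+\zeta/\prod_i(1+w_i)$ maps $D^d$ into $D$, so by continuity it maps $(\partial C)^d$ into $C$. In each variable, $\Phi$ is holomorphic near $C$ and tends to $1\in C$ at infinity. The set $C$ is an intersection of closed half-planes. Applying the maximum principle for harmonic functions to one variable at a time, we conclude that $\Phi(C^d)\subseteq C$. This is (iii).

If $L\subseteq\QQ[\iota]$, run the same argument with $D_\QQ\subseteq\QQ[\iota]$ in place of $D$. The positive combination in the second item solves a non-singular rational linear system, so it has rational coefficients. All the other steps only need $t$ to range over a dense subset of $[0,\infty)$.
\end{proof}

\section{The boundary curve}\label{sec:curve}

We now justify Definition~\ref{def:omega} and identify $R_d(\theta)$ as a maximum. Fix an integer $d\ge2$ and an angle $\theta\in(0,\pi)$. For the moment, let $c=a+b$ be an arbitrary number in $[\theta,\pi]$, and put
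\[
\xi:=\frac{c-\theta}k,\qquad\eta:=\frac{c+\theta}k,\qquad\text{so that}\qquad\gamma_+=b-\xi,\qquad\gamma_-=a-\eta .
\]
We will use the identities
\begin{equation}\label{eq:angles}
\theta+d\xi=c-\xi=a+\gamma_+,\qquad d\eta-\theta=c-\eta=b+\gamma_- .
\end{equation}
Both of these angles lie in $(0,\pi)$. With $c$ fixed, \eqref{eq:F} defines $F_+$ for $0<a<c-\xi$, and $F_-$ for $\eta<a<c$. The two intervals overlap, because $\xi+\eta=2c/k<c$.

\begin{lemma}\label{lem:max}
For each $c\in[\theta,\pi]$, the quantity $F_+$ is strictly increasing in $a$ and $F_-$ is strictly decreasing in $a$. They agree at exactly one point $a(c)\in(\eta,c-\xi)$. Their common value $r(c)$ is maximized over $[\theta,\pi]$ at the unique solution of \eqref{eq:c}, which lies in $(\theta,\pi)$.
\end{lemma}

\begin{proof}
Regard $F_\pm$ as functions of two independent variables $a$ and $b$. Differentiating, and using \eqref{eq:angles}, we find
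\begin{align*}
p_+:=\partial_a\log F_+&=\frac{\sin(c-\xi)}{\sin a\,\sin\gamma_+},&
q_+:=-\partial_b\log F_+&=\frac{d\sin\xi}{\sin b\,\sin\gamma_+},\\
p_-:=\partial_b\log F_-&=\frac{\sin(c-\eta)}{\sin b\,\sin\gamma_-},&
q_-:=-\partial_a\log F_-&=\frac{d\sin\eta}{\sin a\,\sin\gamma_-}.
\end{align*}
Thus $p_\pm>0$ and $q_\pm\ge0$, which gives the monotonicity at fixed $c$. As $a\downarrow\eta$ we have $F_-\to\infty$. As $a\uparrow c-\xi$ we have $F_+\to\infty$; if $\xi=0$, this is because $F_+=\sin a/\sin b$ and $c=\theta<\pi$. So there is exactly one crossing, and it depends smoothly on $c$ by the implicit function theorem.

Let a dot denote the derivative in $c$ along the crossing. Then $\dot a+\dot b=1$, and
\[
\dot r/r=p_+\dot a-q_+\dot b=p_-\dot b-q_-\dot a .
\]
Solving these equations gives
\[
\frac{\dot r}{r}=\frac{p_+p_--q_+q_-}{p_++p_-+q_++q_-}.
\]
Put $\Psi(c):=d^2\sin^2(c/k)-\sin^2(dc/k)$. By the identity $\sin(u+v)\sin(u-v)=\sin^2u-\sin^2v$, the sign of $\dot r$ is that of
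\[
\sin(c-\xi)\sin(c-\eta)-d^2\sin\xi\,\sin\eta=(d^2-1)\sin^2(\theta/k)-\Psi(c).
\]
Now $\Psi'(c)=\frac dk\big(d\sin\frac{2c}k-\sin\frac{2dc}k\big)$ is positive on $(0,\pi]$, because $|\sin du|<d\sin u$ for $0<u<\pi$. Moreover,
\[
\Psi(\theta)<(d^2-1)\sin^2(\theta/k)<(d^2-1)\sin^2(\pi/k)=\Psi(\pi),
\]
where the first inequality holds since $\sin(d\theta/k)>\sin(\theta/k)$. Hence $\dot r$ changes sign exactly once, from positive to negative, and it does so at the solution of \eqref{eq:c}.
\end{proof}

The definition of $R_\infty(\theta)$ is also unambiguous. The function $c^2-\sin^2c$ increases from $0$ to $\pi^2$ on $[0,\pi]$. For fixed $c\in(\theta,\pi)$, as $a$ runs over $(0,c)$, the quantity $F_+$ in \eqref{eq:inf} increases from $0$ to $\infty$, and $F_-$ decreases from $\infty$ to $0$.

\begin{lemma}\label{lem:cont}
For every $2\le d\le\infty$, the function $R_d$ is continuous on $[0,\pi]$. Moreover, $R_d(\theta)\to R_\infty(\theta)$ as $d\to\infty$, for each $\theta$.
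\end{lemma}

\begin{proof}
Let $c$ be as in Definition~\ref{def:omega}; it is a continuous function of $\theta$. By monotonicity, $R_d(\theta)$ lies between $F_+$ and $F_-$ for \emph{every} splitting $c=a+b$ at which both are defined. So in each limit it suffices to find splittings along which $F_+$ and $F_-$ both tend to the claimed value.

If $\theta\to\theta_0\in(0,\pi)$, keep $a$ at its value for $\theta_0$.

If $\theta\to0$, then $c\to0$. The left side of the equation for $c$ is $O(c^4)$, so $\theta=O(c^2)$. Take $a=b=c/2$. Then $F_\pm$ tend to $(k/(k-2))^k$, or to $e^2$ when $d=\infty$.

If $\theta\to\pi$, then $c\to\pi$. Take $a=\pi/2+\pi/k$, or $a=\pi/2$ when $d=\infty$. Then $F_\pm\to1$.

Finally, let $d\to\infty$ with $\theta\in(0,\pi)$ fixed. The solution of \eqref{eq:c} tends to the solution of $c^2-\sin^2c=\theta^2$, and the expressions \eqref{eq:F} tend locally uniformly to those in \eqref{eq:inf}. Keep $a$ at its value for $d=\infty$. For $\theta\in\{0,\pi\}$ the convergence is immediate.
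\end{proof}

\section{The exact zero-free region}\label{sec:region}

By Theorem~\ref{thm:criterion}, it remains to decide which numbers are admissible for some sector. In the first three lemmas below, $d$ is finite and $\zeta=re^{\iota\theta}$ with $r>0$ and $0<\theta<\pi$.

\begin{lemma}\label{lem:nec}
If $\zeta$ is admissible for some sector, then $r\le R_d(\theta)$.
\end{lemma}

\begin{proof}
Let the sector be $C(a,b)$, and assume first that $c:=a+b\ge\theta$. We test admissibility on two points.

If $b>\xi$, let every $w_i$ be the point $w$ on the ray of angle $-b$ with $\arg(1+w)=-\xi$. By \eqref{eq:sine} and \eqref{eq:angles}, the number $Y=\zeta/(1+w)^d$ has modulus $r(\sin\gamma_+/\sin b)^d$ and argument $a+\gamma_+$. So \eqref{eq:U} gives
\begin{equation}\label{eq:test1}
r\sin^k\gamma_+\le\sin a\,\sin^db .
\end{equation}
If $a>\eta$, let every $w_i$ be the point $w$ on the ray of angle $a$ with $\arg(1+w)=\eta$. Now $Y$ has modulus $r(\sin\gamma_-/\sin a)^d$ and argument $-b-\gamma_-$, so \eqref{eq:L} gives
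\begin{equation}\label{eq:test2}
r\sin^k\gamma_-\le\sin b\,\sin^da .
\end{equation}

If $a\le a(c)$, then $b>\xi$. In this case \eqref{eq:test1} shows that $a>0$ and that $r\le F_+\le r(c)$. If $a\ge a(c)$, then $a>\eta$, and \eqref{eq:test2} shows that $b>0$ and that $r\le F_-\le r(c)$. In both cases $r\le R_d(\theta)$ by Lemma~\ref{lem:max}.

If $a+b<\theta$, increase $b$ to $\theta-a$, so that $\xi=0$. The first test now uses $w=0$, and the second uses the ray of angle $a$. Both test points lie in the original sector. Hence $1+Y$ lies in the original sector, and so in the enlarged one. Thus \eqref{eq:test1} and \eqref{eq:test2} hold for the new angles, and the same argument applies.
\end{proof}

For the converse we must control products whose arguments wind around the origin many times. The next lemma shows that a logarithmic spiral tangent to one side of the shifted sector never leaves it.

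\begin{lemma}\label{lem:spiral}
Let $a,b>0$ with $a+b<\pi$, and let $0<\gamma\le\min\{b,\pi/2\}$. Put
\[
M(\alpha):=\frac{\sin a}{\sin\gamma}\,e^{-(\alpha-a-\gamma)\cot\gamma}.
\]
If $\alpha\ge0$ and $0\le m\le M(\alpha)$, then $1+me^{\iota\alpha}\in C(a,b)$.
\end{lemma}

\begin{proof}
Since $\log\sin$ is concave on $(0,\pi)$,
\begin{equation}\label{eq:logsin}
\sin\psi\le\sin\beta\cdot e^{(\psi-\beta)\cot\beta}\qquad(0<\beta<\pi,\ -\pi\le\psi\le2\pi).
\end{equation}
Here the left side is non-positive when $\psi\notin(0,\pi)$. As $\cot\gamma\ge0$, the function $M$ is non-increasing, so we may reduce $\alpha$ modulo $2\pi$ to the range $[0,2\pi)$.

If $\alpha\le\pi$, then \eqref{eq:logsin} with $\beta=\gamma$ gives $M(\alpha)\sin(\alpha-a)\le\sin a$. Hence \eqref{eq:U} holds for $Y=me^{\iota\alpha}$, which suffices in the upper half-plane. Taking $\alpha=\pi$ also shows that $M(\pi)\le1$.

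If $\alpha=\pi+u$ with $0<u<\pi$, then $m\le e^{-u\cot\gamma}\le e^{-u\cot b}$. By \eqref{eq:logsin} with $\beta=b$, we get $m\sin(b+u)\le\sin b$. This is \eqref{eq:L}, which suffices in the lower half-plane.
\end{proof}

\begin{lemma}\label{lem:suff}
If $r\le R_d(\theta)$, then $\zeta$ is admissible for $C(a,b)$, where $a$ and $b$ are the angles of Definition~\ref{def:omega}.
\end{lemma}

\begin{proof}
We have $0<\gamma_+<b$, $0<\gamma_-<a$ and $a+b<\pi$. We first show that $\gamma_\pm\le\pi/2$. The equation $F_+=F_-$ reads
\[
\Big(\frac{\sin\gamma_+}{\sin\gamma_-}\Big)^{d+1}=\Big(\frac{\sin b}{\sin a}\Big)^{d-1}.
\]
If $\gamma_->\pi/2$, then $a>\pi/2$ and $b<\pi-a$, so that $\sin\gamma_+<\sin b<\sin a<\sin\gamma_-$. This makes the left side smaller than the right, a contradiction. The case $\gamma_+>\pi/2$ is symmetric.

Let $w\in C(a,b)$ and $y:=\arg(1+w)\in(-b,a)$. The inequalities $\Im(e^{-\iota a}w)\le0\le\Im(e^{\iota b}w)$ give $\log|1+w|\ge g(y)$, where
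\[
g(y):=\begin{cases}\log\dfrac{\sin a}{\sin(a-y)},&0\le y<a,\\[2mm] \log\dfrac{\sin b}{\sin(b+y)},&-b<y\le0.\end{cases}
\]
Each branch of $g$ is convex, and the one-sided derivatives at $0$ satisfy $-\cot b<\cot a$. So $g$ is convex, and it lies above its tangents at $-\xi$ and $\eta$:
\begin{align*}
g(y)&\ge\log\frac{\sin b}{\sin\gamma_+}-(y+\xi)\cot\gamma_+,&
g(y)&\ge\log\frac{\sin a}{\sin\gamma_-}+(y-\eta)\cot\gamma_- .
\end{align*}

Now take $w_1,\dots,w_d\in C(a,b)$, and let $y_i:=\arg(1+w_i)$. Write
\[
\frac{\zeta}{\prod_i(1+w_i)}=me^{\iota\alpha},\qquad \alpha:=\theta-\sum_iy_i .
\]
Sum each tangent inequality over $i$, and use \eqref{eq:angles} together with $r\le F_\pm$. This gives
\[
m\le\frac{\sin a}{\sin\gamma_+}\,e^{-(\alpha-a-\gamma_+)\cot\gamma_+}
\qquad\text{and}\qquad
m\le\frac{\sin b}{\sin\gamma_-}\,e^{-(-\alpha-b-\gamma_-)\cot\gamma_-}.
\]
If $\alpha\ge0$, apply Lemma~\ref{lem:spiral} to the first bound. If $\alpha\le0$, apply it to the second, after complex conjugation and with $a$ and $b$ exchanged. In either case $1+me^{\iota\alpha}\in C(a,b)$.
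\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
By Lemma~\ref{lem:cont}, $\overline{\Omega_d}=\{re^{\iota\theta}:r\le R_d(|\theta|)\}$. Let $d$ be finite. For $\Im\zeta>0$, both parts follow from Theorem~\ref{thm:criterion} with $L=\{\zeta\}$, together with Lemmas~\ref{lem:nec} and~\ref{lem:suff}. The case $\Im\zeta<0$ follows by conjugation. For $\zeta\ge0$ there are no zeros, and for $-1\le\zeta<0$ there are none by Theorem~\ref{thm:shearer}. For $\zeta<-1$, a single vertex of weight $-1/\zeta$ gives a zero.

The classes $\cL_{d+1}$ increase with $d$, so the finite case shows that $R_d$ is non-increasing in $d$ on $(0,\pi)$, and hence on $[0,\pi]$. Lemma~\ref{lem:cont} then gives $\overline{\Omega_\infty}=\bigcap_d\overline{\Omega_d}$. Every graph lies in some $\cL_{d+1}$, so the case $d=\infty$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Suppose that $\lambda/\rho(G)\in\Omega_d$. As $\Omega_d$ is open, we can write $\lambda=\zeta x$ with $\zeta\in\Omega_d$ and $0<x<\rho(G)$. The constant vector $x$ lies in $\cS(G)$, so $Z_G(\lambda)\ne0$ by Theorem~\ref{thm:weighted}(a).

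Conversely, the non-real Gaussian rationals outside $\overline{\Omega_d}$ are dense in $\CC\setminus\Omega_d$. We show that each such $\zeta$ is a normalized root. Theorem~\ref{thm:weighted}(b) provides a tree $T\in\cG_{d+1}$ and weights $x_v=m_v/m$, with integers $m_v\ge0$ and $m\ge1$, such that $\bx\in\cS(T)$ and $Z_T(\zeta\bx)=0$.

Replace each vertex $v$ of $T$ by a clique of size $m_v$, and join two cliques completely when the corresponding vertices are adjacent. The resulting graph $H$ lies in $\cL_{d+1}$, because each edge of $T$ gives one clique of $H$. It satisfies $Z_H(\lambda)=Z_T(m\lambda\bx)$. Hence $\zeta/m$ is a root of $Z_H$, and $\rho(H)>1/m$ by Theorem~\ref{thm:shearer}(c).

Let $G$ be the disjoint union of $H$ and $K_m$. Then $G\in\cL_{d+1}$ and $Z_G(\lambda)=(1+m\lambda)Z_H(\lambda)$. So $\rho(G)=1/m$, and the root $\zeta/m$ normalizes to $\zeta$.
\end{proof}

\section{Bounded degree graphs and repulsive gases}\label{sec:cons}

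\begin{corollary}\label{cor:bounded}
Let $d\ge2$ be an integer and let $k=d+1$.
\begin{enumerate}
\item[(a)] If $G\in\cL_{d+1}$, then every root $\lambda=|\lambda|e^{\iota\theta}$ of $Z_G$, with $|\theta|\le\pi$, satisfies
\[
|\lambda|\ \ge\ \rho(G)\,R_d(|\theta|)\ \ge\ \rho(G)\left(\frac{\cos(\theta/k)}{\cos(\pi/k)}\right)^{k}.
\]
\item[(b)] If $G\in\cG_{d+1}$, then $Z_G$ has no root in $\lambda^*(d)\,\overline{\Omega_d}$. The interior of this set contains $[0,\lambda_c(d))$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first inequality in (a) is Theorem~\ref{thm:roots}. For the second, let $0<\theta<\pi$ and take $c=\pi$ in Lemma~\ref{lem:max}. The splitting $a=\pi/2+\theta/k$, $b=\pi/2-\theta/k$ has $\gamma_\pm=\pi/2-\pi/k$. So $F_+$ and $F_-$ both equal $(\cos(\theta/k)/\cos(\pi/k))^k$, and this value is at most $R_d(\theta)$. The remaining angles follow by symmetry and continuity. Part (b) follows from Theorem~\ref{thm:weighted}(a) with all weights equal to $\lambda^*(d)$.
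\end{proof}

\begin{remark}\label{rem:compare}
At angle $\pi-\phi$, the region in (b) extends beyond the radius $\lambda^*(d)$ by a factor of at least $1+\phi\tan(\pi/k)-O(\phi^2)$. The corresponding gain in Theorem 6.1 of~\cite{BCSV} is of order $\phi^2$. Near the positive axis the region in (b) reaches $\lambda_c(d)$, whereas the explicit radius in Theorem 8.1 of~\cite{BCSV} tends to $2/d$. On the imaginary axis, however, the radius $\tan(\pi/(2d))$ from~\cite{BCSV} is the larger one when $d$ is large.
\end{remark}

The case $d=\infty$ extends to every gas with a repulsive pair interaction, on a lattice or in the continuum. Let $(X,\mu)$ be a finite measure space, let $W:X^2\to[0,1]$ be symmetric and measurable, and put
\[
\Xi(\lambda):=\sum_{j\ge0}\frac{\lambda^j}{j!}\int_{X^j}\prod_{i<l}W(p_i,p_l)\,d\mu^{j}(p).
\]

\begin{corollary}\label{cor:gas}
If $\Xi$ has no zero in the disk $|\lambda|<\rho$, then it has no zero in $\rho\,\Omega_\infty$.
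\end{corollary}

\begin{proof}
We may assume that $m:=\mu(X)>0$. Sample $n$ independent points from $\mu/m$, and join each pair $p,p'$ independently with probability $1-W(p,p')$. The fraction of $j$-subsets that are independent has mean $m^{-j}\int\prod W\,d\mu^j$ and variance $O_j(1/n)$. So we can choose $n$-vertex graphs $G_n$ along which all these fractions converge to their means.

The $j$th coefficient of $Z_{G_n}(m\lambda/n)$ is at most $m^j/j!$. Hence $Z_{G_n}(m\lambda/n)\to\Xi(\lambda)$ locally uniformly. For any $0<\rho'<\rho$, it follows that $\rho(G_n)>m\rho'/n$ for large $n$. By Theorem~\ref{thm:weighted}(a), the approximating polynomials then have no zero in $\rho'\Omega_\infty$. Since $\Xi(0)=1$, Hurwitz's theorem shows that $\Xi$ has no zero there either. Let $\rho'\uparrow\rho$.
\end{proof}

Michelen and Perkins~\cite{MP} proved analyticity of the pressure for repulsive gases up to $e^2$ times the classical cluster expansion bound. Corollary~\ref{cor:gas} shows that the factor $e^2$ applies to the true radius of convergence in each volume, and gives the optimal factor in every complex direction.

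\section{The computational threshold}\label{sec:complexity}

We use two known results. The first is Barvinok's interpolation lemma \cite[Section 2.2]{Barvinok}. If a polynomial $P$ of degree at most $n$ has $P(0)=1$ and no zero in a fixed neighborhood of $[0,1]$, then a multiplicative $\varepsilon$-approximation of $P(1)$ can be computed in polynomial time from the first $O(\log(n/\varepsilon))$ Taylor coefficients of $\log P$.

The second is the case $\Delta=3$ of \cite[Theorem 1]{BGGS}. The cardioid for that degree lies in the disk $|\lambda|\le4$, so it gives the following.

\begin{theorem}[\textbf{\cite{BGGS}}]\label{thm:BGGS}
Let $\lambda\in\QQ[\iota]\setminus[0,\infty)$ with $|\lambda|>4$. It is \#P-hard to approximate $|Z_H(\lambda)|$ within a factor $1.01$ on graphs $H$ of maximum degree at most $3$.
\end{theorem}

The reduction needs a tree that has an effective complex activity of constant size but uses up very little of Shearer's region.

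\begin{lemma}\label{lem:gadget}
Let $d$ be finite, and let $\zeta\in\QQ[\iota]$ lie outside $\overline{\Omega_d}\cup[0,\infty)$. For every rational $M\ge|\zeta|$, the number $-M$ is rationally reachable from $\{\zeta\}$, with $j=1$ in the last application of \eqref{eq:rule}.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:weighted}(b), there is a tree $T\in\cG_{d+1}$ with rational $\bx\in\cS(T)$ and $Z_T(\zeta\bx)=0$. Choose one with the fewest vertices, and root it at a vertex $o$ of degree at most one. Every vertex then has at most $d$ children, and $Q(A)\ne0$ for each proper subset $A$ of the vertices.

Let $T_v$ be the subtree rooted at $v$. Lemma~\ref{lem:rec} with $K=\{v\}$ gives
\[
\frac{Q(T_v)}{Q(T_v-v)}=1+t_v(1+Y_v),\qquad Y_v=\frac{\zeta}{\prod_{u\text{ child of }v}\big(1+t_u(1+Y_u)\big)},
\]
with rational $t_v\ge0$. So every $Y_v$ is rationally reachable, and at the root we have $t_o(1+Y_o)=-1$. Hence $D_\QQ$ contains all non-positive rationals. If $\zeta$ is real, then $\zeta<0$, and $w_1=-1-\zeta/M\le0$ proves the lemma.

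Suppose that $\zeta$ is not real. Using two factors of the form $1-t$ in \eqref{eq:rule}, we reach $m\zeta$ for every non-zero rational $m$. We claim that every non-real $Y\in\QQ[\iota]$ is rationally reachable.

Write $\zeta/Y=\kappa+\kappa'\zeta$ with $\kappa,\kappa'\in\QQ$. Here $\kappa\ne0$, because $Y$ is not real. If $\kappa'=0$ we are done. Otherwise choose a rational $t>0$ with $1+t\ge\kappa$, and put
\[
m:=\frac{\kappa'(1+t)}{\kappa t},\qquad w_1:=\frac{\kappa}{1+t}-1\le0,\qquad w_2:=t(1+m\zeta).
\]
Then $w_1,w_2\in D_\QQ$ and $(1+w_1)(1+w_2)=\kappa+\kappa'\zeta$, which proves the claim.

Finally, take $Y_1=-2-\zeta/M$ and $t_1=1$. Then $\zeta/(1+t_1(1+Y_1))=-M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complexity}]
(a) Replacing $(\zeta,\bx)$ by $(\zeta/(1+\delta),(1+\delta)\bx)$ reduces us to the case $\zeta\in\Omega_d$ and $\bx\in\cS(G)$. The domain $\Omega_d$ is open and star-shaped. So by Theorem~\ref{thm:weighted}, the polynomial $P(\tau):=Z_G(\tau\zeta\bx)$ has no zero in a neighborhood of $[0,1]$ that depends only on $d$ and $\zeta$. It remains to compute $\log P$ up to order $\ell=O(\log(n/\varepsilon))$.

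We do this as in~\cite{PatelRegts}. M\"obius inversion gives
\[
\log P=\sum_{A\subseteq V}\varphi_A,\qquad \varphi_A:=\sum_{B\subseteq A}(-1)^{|A\setminus B|}\log Z_B(\tau\zeta\bx).
\]
The series $\varphi_A$ collects the monomials of $\log Z_G$ whose set of variables is exactly $A$. It is therefore $O(\tau^{|A|})$, and it vanishes when $G[A]$ is disconnected. There are $n\Delta^{O(\ell)}$ connected sets of size at most $\ell$, and they can be listed in time polynomial in this bound. Each $\varphi_A$ is computed to order $\ell$ with $2^{O(\ell)}$ arithmetic operations.

For (b) and (c) we may assume that $d$ is finite, since $\overline{\Omega_\infty}=\bigcap_d\overline{\Omega_d}$.

(b) Fix a rational $M\ge\max\{10,|\zeta|\}$. Apply Lemmas~\ref{lem:gadget} and~\ref{lem:realize} with $Y=-M$ and $s=1/(2M)$. We obtain a rationally weighted tree $(T,o)$ whose root has one child. By \eqref{eq:realize}, gluing $T$ to a graph at $o$ has two effects. It multiplies the partition function by the non-zero constant $Z_{T-o}$. It also gives $o$ the effective activity $sY=-1/2$ at $\zeta\bx$, and the effective activity $-s$ at $-\bx$.

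Fix a rational $\sigma\in(0,1/20]$ with $\sigma|\zeta|<1/4$. Given a graph $H$ of maximum degree at most $3$, form $H'$ by subdividing every edge twice. Identify each new vertex with the root of its own copy of $T$, and give each original vertex $p$ the weight $x_p:=\sigma2^{-\deg p}$. The resulting graph $G$ lies in $\cG_{d+1}$.

Sum over the states of the two new vertices on an edge $pq$. This gives $1-\frac12-\frac12=0$ if neither of $p,q$ is occupied, $\frac12$ if exactly one is, and $1$ if both are. So the \emph{unoccupied} original vertices must form an independent set $I$ of $H$, and $I$ has weight $\prod_{p\in I}2^{-\deg p}\prod_{p\notin I}\zeta x_p$. Therefore
\[
Z_G(\zeta\bx)=Z_{T-o}(\zeta\bx)^{2|E(H)|}\cdot\prod_{p\in V(H)}(\zeta x_p)\cdot Z_H\Big(\frac1{\sigma\zeta}\Big).
\]
The prefactor is non-zero and computable in polynomial time, and Theorem~\ref{thm:BGGS} applies to $\lambda=1/(\sigma\zeta)$.

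It remains to verify the promise on $\bx$. Since $s\le1/20$, by continuity there is a $\delta\in(0,1)$, depending only on $T$, with the following property. After scaling by $1+\delta$, the weights of $T$ still lie in $\cS(T)$, and the effective weight of $o$ is at most $1/10$. All effective weights on $H'$ are then at most $1/10<4/27=\lambda^*(2)$, so they lie in $\cS(H')$. Now raise the scaled weights outside $H'$ from $0$ to their final values, and then those on $H'$. The partition function at the negated weights stays positive along this path. By Theorem~\ref{thm:shearer}(b), $(1+\delta)\bx\in\cS(G)$.

(c) Since $\lambda^*(d)R_d(0)=\lambda_c(d)$, we can choose a rational $x$ and a $\delta>0$ with $(1+\delta)x\le\lambda^*(d)$ and $\zeta x>\lambda_c(d)$. The constant vector $x$ satisfies the promise for every $G\in\cG_{d+1}$. Sly and Sun~\cite{SlySun} proved that, for $\lambda>\lambda_c(d)$, there is no randomized fully polynomial approximation scheme for $Z_G(\lambda)$ on $\cG_{d+1}$ unless NP${}={}$RP. Apply this with $\lambda=\zeta x$.
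\end{proof}

\end{document}
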